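\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Sp}{\mathcal{S}}
\newcommand{\T}{\mathcal{T}}
\DeclareMathOperator{\tp}{top}
\DeclareMathOperator{\bt}{bot}

\begin{document}

\title[Relative hyperbolicity of RFRS groups]{Relative hyperbolicity of finitely generated RFRS groups and subgroups of free pro-$p$ groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a finitely generated virtually RFRS group. We prove that $G$ is hyperbolic relative to its maximal finitely generated, not virtually cyclic subgroups with vanishing first $L^2$-Betti number, and that every finitely generated subgroup of $G$ is relatively quasiconvex. In particular every finitely generated abstract subgroup of a free pro-$p$ group is finitely presented and hyperbolic relative to abelian subgroups, the pronilpotent completion of a finitely generated free group has no homology above degree $2$, and finitely generated parafree groups are hyperbolic and linear.
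\end{abstract}

\maketitle

\section{Introduction}

Parafree groups were introduced by Baumslag in \cite{Ba1}. They are the residually nilpotent groups that have the same lower central quotients as some free group. In \cite{Ko} Kochloukova proved Ellis's conjecture on commutator identities in free groups and extended it to the finitely generated parafree groups whose second and third integral homology vanish. That hypothesis reflects how little is known about the structure of these groups. The following questions, see \cite{Ba2}, are listed as open by Ionin and Mikhailov in \cite{Io-M}.

\medskip
{\bf Baumslag's Problems} {\it Is a finitely generated parafree group $P$ finitely presented? Is it hyperbolic? Is it linear? Do $H_2(P,\Z)=0$ and $cd(P)\leq 2$ hold?}

\medskip
Such a group embeds in the pronilpotent completion $\mathcal F$ of a finitely generated free group $F$, and $\mathcal F$ embeds in the free pro-$p$ group $\widehat F_p$. We regard both completions as abstract groups. For non-cyclic $F$ Bousfield proved that $H_2(\mathcal F,\Z)$ is uncountable \cite{Bo1}, and whether $H_3(\mathcal F,\Z)$ vanishes is recorded as unknown in \cite{Ko}. He also proved that $H_n(\widehat F_p,\Z/p)$ is uncountable for $n=2$ or $n=3$ \cite{Bo2}. Ivanov and Mikhailov showed that this happens for $n=2$ \cite{Iv-M}.

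The finitely generated subgroups of these completions are residually finite rationally solvable (RFRS) in the sense of Agol \cite{Ag}. So are the finitely generated subgroups of right-angled Artin groups. Our main result is a structure theorem for the whole class.

Call a group {\it rigid} if it is finitely generated, is not virtually cyclic and has first $L^2$-Betti number $b_1^{(2)}$ equal to $0$. Kielak proved in \cite{Ki} that a rigid virtually RFRS group virtually maps onto $\Z$ with finitely generated kernel. We show how the other groups of the class are built from the rigid ones.

\medskip
{\bf Theorem A} {\it Let $G$ be an infinite, finitely generated, virtually RFRS group.

a) Every rigid subgroup of $G$ lies in a unique maximal rigid subgroup, and the maximal rigid subgroups form finitely many conjugacy classes.

b) $G$ is hyperbolic relative to a set $\mathcal P$ of representatives of these classes. In particular, if $b_1^{(2)}(G)>0$ then $G$ is hyperbolic relative to proper subgroups.

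c) Some normal subgroup of finite index in $G$ maps onto $\Z$ with a kernel $N$ that is the free product of a free group and finitely many finitely generated groups $N\cap P$, one for each $N$-conjugacy class of maximal rigid subgroups $P$.}

\medskip
{\bf Theorem B} {\it In the situation of Theorem A every finitely generated subgroup of $G$ is quasiconvex relative to $\mathcal P$.}

\medskip
We assume neither finite presentability nor a bound on the cohomological dimension. The closest earlier result, and the model for these statements, is Linton's theorem \cite{Li} that finitely generated mapping tori of free groups are relatively hyperbolic and locally relatively quasiconvex. It builds on the work of Feighn and Handel \cite{F-H}. For limit groups relative hyperbolicity is due to Alibegovi\'c \cite{Al} and Dahmani \cite{Da}, and local relative quasiconvexity to Dahmani. Osin proved that finitely presented, virtually indicable groups with $b_1^{(2)}>0$ are acylindrically hyperbolic \cite{Os}. For finitely generated RFRS groups of cohomological dimension $2$, Fisher showed that $b_2^{(2)}=0$ implies virtually free-by-cyclic \cite{Fi}, and Fisher, Linton and S\'anchez-Peralta showed that $b_2^{(2)}=0$ is equivalent to coherence \cite{FLS}. By Linton's appendix to \cite{FLS}, cubulated locally quasiconvex hyperbolic groups are virtually free-by-cyclic.

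\medskip
{\bf Corollary C} {\it An infinite, finitely generated, virtually RFRS group is hyperbolic and locally quasiconvex if and only if it has no subgroup $M\rtimes\Z$ with $M$ infinite and finitely generated. In this case it is virtually free-by-cyclic and virtually compact special.}

\medskip
In a free pro-$p$ group all rigid subgroups are abelian, and in $\mathcal F$ there are none. This gives the next two results.

\medskip
{\bf Theorem D} {\it Let $\mathbf F$ be a non-trivial free pro-$p$ group, viewed as an abstract group.

a) Every finitely generated subgroup of $\mathbf F$ is finitely presented and hyperbolic relative to free abelian subgroups of finite rank. The intersection of two finitely generated subgroups is finitely generated.

b) For $n\geq 3$ and every $\Z\mathbf F$-module $W$ we have $H_n(\mathbf F,W)\simeq\bigoplus_A H_n(A,W)$, where $A\simeq\Z_p$ runs over the maximal abelian subgroups up to conjugacy. In particular $H_n(\mathbf F,\Z/p)=0$ for $n\geq 3$.}

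\medskip
{\bf Theorem E} {\it Every finitely generated subgroup of $\mathcal F$ is hyperbolic, locally quasiconvex, virtually compact special, linear over $\Z$ and of cohomological dimension at most $2$. Hence $H_n(\mathcal F,W)=0$ for $n\geq3$ and every module $W$. All of Baumslag's Problems above have positive answers.}

\medskip
Thus the homological hypothesis in \cite[Theorem B]{Ko} always holds. For non-cyclic $F$ the homological dimension of $\mathcal F$ is $2$. We do not determine its cohomological dimension.

The proof of Theorem A starts from an affine action on a vector space over the Linnell division ring. The idea of using such cocycles to study maximal subgroups with $b_1^{(2)}=0$ is due to Peterson and Thom \cite{P-T}. We choose a basis consisting of edges of a Cayley graph and apply Kielak's theorem modulo this basis. As in the theory of Bieri, Neumann and Strebel \cite{BNS}, the other edges can then be pushed into a strip of bounded height. Linear independence forces each basis edge far from the strip to disconnect the resulting graph, so $N$ has many free splittings. From these we deduce a linear isoperimetric inequality. This last step is a homological variant of the combination theorems of \cite{B-F}, \cite{M-R}.

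\section{Preliminaries}

\subsection{RFRS groups and the Linnell division ring}
A group $H$ is RFRS if it has a chain $H=H_0\geq H_1\geq\ldots$ of normal subgroups of finite index, with trivial intersection, such that $H_{i+1}$ contains the kernel of $H_i\to H_1(H_i,\Q)$. Such groups are torsion-free and the property passes to subgroups. The division closure $\D(H)$ of $\Q H$ in the algebra of affiliated operators has the following standard properties, see \cite{Ki} and \cite[Ch.~10]{Lu}.

\medskip
(D1) $\D(H)$ is a division ring and $b_i^{(2)}(H)=\dim_{\D(H)}H_i(H,\D(H))$.

(D2) If $M\leq H$ then $\D(M)\subseteq\D(H)$, and $\D(M)\otimes_{\Q M}\Q H\to\D(H)$ is injective. It is bijective if $M$ has finite index.

(D3) If $H=N\rtimes\langle t\rangle$ then $\D(H)$ is the Ore ring of fractions of the skew Laurent polynomial ring $\D(N)[t^{\pm1}]$. So it embeds in the skew Laurent series rings $\D(N)((t))$ and $\D(N)((t^{-1}))$.

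\medskip
By (D3), $b_1^{(2)}(N\rtimes\Z)=0$ if $N$ is finitely generated and $b_2^{(2)}(N\rtimes\Z)=0$ if $N$ is free. We need Kielak's theorem only in homological degree $0$.

\begin{theorem}\cite[Thm.~5.2]{Ki}\label{Kielak}
Let $G_0\neq1$ be a finitely generated RFRS group and $Q$ a finitely generated $\Q G_0$-module with $\D(G_0)\otimes_{\Q G_0}Q=0$. Then there is a subgroup $H=N\rtimes\langle t\rangle$ of finite index, with $t\neq 1$, such that
$$\Q N((t))\otimes_{\Q H}Q=0=\Q N((t^{-1}))\otimes_{\Q H}Q.$$
\end{theorem}

The conclusion passes to subgroups of finite index in $H$, since the two tensor products do not change.

\subsection{Relatively hyperbolic groups}\label{relhyp}
Edges of graphs are oriented and actions preserve the orientation. We write $|z|$ for the $\ell^1$-norm of a chain $z$. A circuit is a simple closed path.

\begin{theorem}[Mart\'inez-Pedroza \cite{MP}]\label{criterion}
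Let $G$ act on a connected graph $\Gamma$, freely on the edges and with finitely many orbits of edges. Suppose that there are finitely many orbits of closed paths and a constant $C$ such that every circuit of length $n$ is, as an integral cycle, a sum of at most $Cn$ of these paths and their inverses. Then $\Gamma$ is fine and hyperbolic, and $G$ is hyperbolic relative to representatives of the conjugacy classes of infinite vertex stabilisers.
\end{theorem}

In this situation a subgroup $J$ is relatively quasiconvex if $\Gamma$ has a non-empty, connected, quasi-isometrically embedded $J$-invariant subgraph with finitely many $J$-orbits of edges \cite{MP-W}.

\subsection{Trees}\label{trees}
Let a group $A$ act on a tree with trivial edge stabilisers. By \cite{Se}, $A$ is the free product of a free group and one vertex stabiliser for each orbit of vertices. A non-trivial element fixes at most one vertex. If every element of $A$ is elliptic, i.e.\ fixes a vertex, then $A$ fixes a vertex.

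\begin{lemma}\label{polygon}
Let a closed path in a tree be a concatenation of geodesics, $n$ of which are marked. Suppose that any two marked geodesics cross at most $B$ edges in opposite directions. Then the total length of the marked geodesics is at most $4Bn$ plus the total length of the others.
\end{lemma}

\begin{proof}
Cancelling backtracks gives a non-crossing matching of the steps of the path. Matched steps cross the same edge in opposite directions, so they belong to different geodesics. Join two marked geodesics if they contain matched steps. This gives a simple outerplanar graph, so it has at most $2n$ edges. Each edge accounts for at most $2B$ steps, and the remaining marked steps are matched with unmarked ones.
\end{proof}

\section{Proof of Theorem A}

\subsection{The affine action}
Let $G_0$ be an RFRS subgroup of finite index in $G$, let $\Gamma_0$ be the Cayley graph of $G$ for a finite generating set and let $I$ be the augmentation ideal of $\Q G$. The space $V=\D(G_0)\otimes_{\Q G_0}I$ is spanned by the boundaries $\partial u$ of the edges $u$. Choose a union $E$ of $G_0$-orbits of edges such that the boundaries of orbit representatives form a basis of $V$.

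Apply Theorem \ref{Kielak} to $Q=I/\partial(\Q E)$. We obtain $H=N\rtimes\langle t\rangle$, which we may take normal in $G$. Let $\chi:H\to\Z$ have kernel $N$ and $\chi(t)=1$. By (D2)
$$V=\D(H)\otimes_{\Q H}I\simeq\D(H)\otimes_{\Q H}\Q E.$$
The map $G\to V$, $g\mapsto1\otimes(g-1)$, is injective, since its composition with $V\to\D(H)\otimes_{\Q H}\Q G$ is. We identify $G$ with its image. In particular $E\neq\emptyset$. Left multiplication by $H$ on $G$ extends to the affine action $h\cdot v=hv+1\otimes(h-1)$ on $V$. Each $h\neq1$ has a unique fixed point $p_h$, and
\begin{equation}\label{fixed}
h\cdot x-h\cdot y=h(x-y),\qquad h\cdot x-x=(h-1)(x-p_h).
\end{equation}

Give each edge $u$ an integer {\it level} $\lambda(u)$ so that $\lambda(hu)=\lambda(u)+\chi(h)$ for $h\in H$. Representatives of level $0$ of the $H$-orbits in $E$ give a $\D(H)$-basis of $V$. For $v\neq0$ let $\tp(v)$ be the largest exponent of $t$ in the expansions of the coordinates of $v$ in $\D(N)((t^{-1}))$. Let $\bt(v)$ be the smallest exponent in their expansions in $\D(N)((t))$. Put $\tp(0)=-\infty$ and $\bt(0)=\infty$.

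The conditions $\tp\leq b$ and $\bt\geq a$ define $\D(N)$-subspaces. So $\tp$ takes finitely many values on any finite-dimensional $\D(N)$-subspace. Multiplication by $h$ adds $\chi(h)$ to both functions. For $0\neq z\in\Q E$ the numbers $\tp(\partial z)$ and $\bt(\partial z)$ are the largest and smallest levels in the support of $z$. Replacing $\chi,\lambda$ by $-\chi,-\lambda$ interchanges $\tp$ and $-\bt$, so every statement below has a mirror image.

\subsection{Free splittings of $N$}
Let $X$ be the union of $G$ and finitely many, possibly no, $H$-orbits of points $p\in V$ with $\chi(H_p)\neq0$. Let $\Gamma$ be a graph on $X$ obtained from $\Gamma_0$ by adding finitely many free $H$-orbits of edges, so that each new vertex is joined to $G$. Extend $\lambda$ equivariantly. We write $\Gamma[a,b]$ for the subgraph consisting of all vertices and the edges with level in $[a,b]$. We write $E_{<a}$ and $E_{>b}$ for the edges of $E$ with the indicated levels.

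\begin{lemma}\label{strip}
There is an integer $K\geq1$ such that $\tp(\partial u)\leq\lambda(u)+K$ and $\bt(\partial u)\geq\lambda(u)-K$ for every edge $u$, and $E\cup\Gamma[j-K,j+K]$ is connected for every $j$.
\end{lemma}

\begin{proof}
The inequalities hold for large $K$ because there are finitely many orbits of edges. Let $C_1$ and $Z_1$ be the rational $1$-chains and $1$-cycles of $\Gamma_0$, so $Q=C_1/(Z_1+\Q E)$. By the choice of $H$, each edge $u$ of $\Gamma_0$ is a finite sum $\sum\xi_iz_i$ with $\xi_i\in\Q N((t^{-1}))$ and $z_i\in Z_1+\Q E$. Truncating the $\xi_i$ shows that $u$ is congruent modulo $Z_1+\Q E$ to a finite chain of edges of level less than $\lambda(u)$. So the endpoints of $u$ are joined in $E\cup\Gamma_0[-\infty,\lambda(u)-1]$. By induction on the level, $E\cup\Gamma_0[-\infty,j]$ is connected for every $j$.

Each new vertex has incident edges of arbitrarily low level, so $E\cup\Gamma[-\infty,j]$ is connected. Similarly $E\cup\Gamma[j,\infty]$ is connected. Hence for large $K$ the endpoints of every edge $u$ are joined both in $E\cup\Gamma[\lambda(u)-K,\lambda(u)-1]$ and in $E\cup\Gamma[\lambda(u)+1,\lambda(u)+K]$. By induction on $|\lambda(u)-j|$ they are joined in $E\cup\Gamma[j-K,j+K]$.
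\end{proof}

A {\it window} is an interval of integers $[a,b]$ with $b-a\geq4K$. Two points $x,y\in X$ are in the same {\it $[a,b]$-class} if $\bt(x-y)\geq a$ and $\tp(x-y)\leq b$. A class is always considered together with its window. We define three $N$-graphs, whose edges have the obvious endpoints:

\medskip
$T_{a,b}$ has the $[a,b]$-classes as vertices and $E_{<a}\cup E_{>b}$ as edges;

$T_b^+$ has the classes of the relation $\tp(x-y)\leq b$ as vertices and $E_{>b}$ as edges;

$T_a^-$ has the classes of the relation $\bt(x-y)\geq a$ as vertices and $E_{<a}$ as edges.

\begin{lemma}\label{split}
These graphs are trees with trivial edge stabilisers. The trees $T_b^+$ and $T_a^-$ are obtained from $T_{a,b}$ by collapsing $E_{<a}$ and $E_{>b}$ respectively. Each $[a,b]$-class $Z$ is the vertex set of a component $\Gamma_Z$ of the graph $(E\cap\Gamma[a,b])\cup\Gamma[a+K,b-K]$.
\end{lemma}

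\begin{proof}
The graph $\Delta=E\cup\Gamma[a+K,b-K]$ is connected. Its edges $u$ outside $E_{>b}$ satisfy $\tp(\partial u)\leq b$. So a chain $z$ in $\Delta$ satisfies $\tp(\partial z)\leq b$ if and only if it avoids $E_{>b}$. Similarly $\bt(\partial z)\geq a$ if and only if $z$ avoids $E_{<a}$. Applied to circuits, this shows that every edge of $E_{<a}\cup E_{>b}$ disconnects $\Delta$. Applied to simple paths, it identifies the three kinds of classes with the components left after removing the corresponding edges from $\Delta$.
\end{proof}

Every vertex of $T_c^{\pm}$ is an endpoint of an edge of $E$, so these trees do not depend on the choice of $X$ and $\Gamma$. Let $\pi_c:X\to T_c^+$ be the natural map. The tree $T_c^+$ is obtained from $T_{c-1}^+$ by collapsing the edges of level $c$.

\begin{lemma}\label{stable}
Let $A\leq N$ be finitely generated. For all sufficiently small $c$ the non-trivial vertex stabilisers of $A$ in $T_c^+$ do not depend on $c$. They are finitely generated, they form finitely many conjugacy classes, and each fixes a point of $V$.
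\end{lemma}

\begin{proof}
By Grushko's theorem, for each $c$ there are finitely many orbits of vertices with non-trivial stabiliser $R$, and the minimal numbers of generators $d(R)$ are finite. Let $\kappa(c)=\sum(2d(R)-1)$, summed over these orbits. Grushko's theorem for the action of each $R$ on $T_{c-1}^+$ gives $\kappa(c-1)\leq\kappa(c)$, with equality only if every $R$ fixes a vertex. So the stabilisers are eventually constant.

Let $R$ be one of the eventual stabilisers and let $g,h\in R$ be non-trivial. For every $c$ the group $R$ fixes some $\pi_c(x)$. Since $g-1$ and $h-1$ are units of $\D(N)$, (\ref{fixed}) gives $\tp(x-p_g)\leq c$ and $\tp(x-p_h)\leq c$. Thus $\tp(p_g-p_h)\leq c$ for all $c$, and $p_g=p_h$.
\end{proof}

\subsection{The maximal rigid subgroups}
Let $\Sp$ be the set of points $p\in V$ with $N_p\neq1$ and $\chi(H_p)\neq0$.

\begin{lemma}\label{special}
If $1\neq g\in N$ is elliptic in every $T_c^+$ then $p_g\in\Sp$. The set $\Sp$ consists of finitely many $N$-orbits, and $N_p$ is finitely generated for $p\in\Sp$.
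\end{lemma}

\begin{proof}
In this proof $\Gamma=\Gamma_0$. Let $\Sp_a$ be the set of points $p_g$, where $1\neq g\in N$ is elliptic in $T_{a,a+4K}$ and in every $T_c^+$. Then $\Sp_a=t^a\cdot\Sp_0$. For a fixed window $N$ acts freely on $\bigsqcup_Z\Gamma_Z$ with finitely many orbits of edges. So the stabilisers $N_Z$ are finitely generated, and they are trivial outside finitely many orbits of classes. By Lemma \ref{stable}, $\Sp_0$ consists of finitely many $N$-orbits.

An element that is elliptic in $T_a^-$ and $T_b^+$ is elliptic in $T_{a,b}$, since an axis would survive in one of the two quotients. Let $1\neq g\in N$ be elliptic in every $T_c^+$ and fix $x\in G$. For $a\leq\bt(g\cdot x-x)$ the element $g$ is elliptic in $T_a^-$, so $t^{-a}\cdot p_g\in\Sp_0$. Two of these points lie in the same $N$-orbit. Hence $\chi(H_{p_g})\neq0$ and $p_g\in\Sp$.

Now let $p\in\Sp$ and choose $h\in H_p$ with $\chi(h)<0$. Then $\tp(h^n\cdot x-p)\to-\infty$ as $n\to\infty$. By (\ref{fixed}), $N_p$ fixes a vertex of every $T_c^+$, and similarly of every $T_c^-$. Hence $p\in\Sp_0$, and $N_p$ fixes a vertex $Z$ of $T_{0,4K}$. It lies in one of the finitely generated groups $R$ given by Lemma \ref{stable} for $A=N_Z$. The point of $V$ fixed by $R$ must be $p$, so $N_p=R$.
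\end{proof}

{\bf Proof of Theorem A a)} For $p\in\Sp$ the group $H_p\simeq N_p\rtimes\Z$ is rigid. Stabilisers of distinct points intersect trivially.

Let $R\leq H$ be rigid, with augmentation ideal $I_R$. By (D1) the map $\D(R)\otimes_{\Q R}I_R\to\D(R)$ is an isomorphism. If $w$ is the preimage of $1$, then $1\otimes(h-1)=(h-1)w$ for all $h\in R$. So $R$ fixes the image $p$ of $-w$ in $V$. If $\chi(R)\neq0$ then $p\in\Sp$, because $R$ is not cyclic. If $R\leq N$ then $R$ fixes a vertex of every $T_c^+$, because a free product of two infinite groups has $b_1^{(2)}\geq1$. Then $p\in\Sp$ by Lemma \ref{special}. Thus the $H_p$ with $p\in\Sp$ are the maximal rigid subgroups of $H$.

The group $G$ permutes these subgroups by conjugation. So the action of $H$ on $\Sp$ extends to $G$, and each $G_p$ is rigid. If $R\leq G$ is rigid, then its normal subgroup $R\cap H$ lies in $H_p$ for a unique $p\in\Sp$, hence $R\leq G_p$. So the maximal rigid subgroups of $G$ are the $G_p$, and Lemma \ref{special} completes the proof. \qed

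\subsection{The geometry of a class}
From now on $X=G\sqcup\Sp$, and $\Gamma$ is obtained from $\Gamma_0$ by joining each $G$-orbit in $\Sp$ to $G$ with one free $G$-orbit of edges. We fix $K$ for this graph. For $Y\subseteq X$ let $[Y]_c$ be the subtree of $T_c^+$ spanned by $\pi_c(Y)$. The letter $C$ denotes constants, which may increase from one occurrence to the next.

\begin{lemma}\label{section}
Fix a window $[a,b]$. For every sufficiently small $c$ there is a constant $C$ such that the $[a,b]$-classes $Z$ have the following properties.

(i) $\pi_c$ is injective on $Z$. The vertices of $[Z]_c$ with non-trivial stabiliser in $N_Z$ are the $\pi_c(p)$ with $p\in Z\cap\Sp$.

(ii) An edge lies in $[Z]_c$ for at most $C$ classes $Z$. If $Z\neq Z'$ then $[Z]_c$ and $[Z']_c$ share at most $C$ edges.

(iii) There is an $N$-equivariant family of maps $\rho_Z:[Z]_c\to\Gamma_Z$, sending edges to paths of length at most $C$, with $\rho_Z\pi_c=id_Z$.

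(iv) There are finitely many $N$-orbits of closed paths such that every integral cycle $z$ in $\Gamma[a+K,b-K]$ is a sum of at most $|z|$ of them and their inverses.
\end{lemma}

\begin{proof}
Classes with one point can be ignored, and the others form finitely many $N$-orbits.

(i) The differences of points of $Z$ span a finite-dimensional $\D(N)$-space. So $\pi_c$ is injective on $Z$ for small $c$. The group $N_Z$ is finitely generated, since it acts cocompactly on $\Gamma_Z$ with finitely generated vertex stabilisers. By Lemmas \ref{stable} and \ref{special}, for small $c$ each non-trivial vertex stabiliser $R$ of $N_Z$ in $T_c^+$ fixes some $p\in\Sp$. As $R$ fixes only one vertex in each of $T_{a,b}$ and $T_c^+$, we have $p\in Z$ and the vertex is $\pi_c(p)$. The converse is clear.

(ii) The tree $[Z]_c$ is the union of the geodesics joining the images of adjacent vertices of $\Gamma_Z$. So the pairs $(Z,e)$ with $e$ an edge of $[Z]_c$ form a finite number $\nu$ of $N$-orbits. Since $N$ acts freely on edges, each $e$ occurs in at most $\nu$ pairs. Hence the triples $(Z,Z',e)$ with $e$ in $[Z]_c\cap[Z']_c$ form at most $\nu^2$ orbits. If two such trees share more than $\nu^2$ edges, then a non-trivial element fixes the vertices $Z$ and $Z'$ of $T_{a,b}$, so $Z=Z'$.

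(iii) By (i), $N_Z$ acts freely on the vertices of $[Z]_c$ outside $\pi_c(Z)$. It acts freely on the edges, with finitely many orbits. So the inverse of $\pi_c|_Z$ extends equivariantly to $[Z]_c$. Do this for one class in each $N$-orbit and translate.

(iv) Extend $\pi_c$ by sending edges to geodesics. We may assume that $z=\sum n_uu$ lies in a single $\Gamma_Z$. Then $\pi_c(z)$ is a cycle in a tree, so it is zero. Thus $z=\sum n_u(u-\rho_Z\pi_c(u))$.
\end{proof}

Translating by powers of $t$, the same $C$ works for all triples $(a+i,b+i,c+i)$, and we take the maps $\rho_Z$ to be $H$-equivariant.

\medskip
{\bf Proof of Theorem A c)} Apply Section \ref{trees} first to the action of $N$ on $T_{a,b}$ and then to the action of each $N_Z$ on $[Z]_c$. By Lemma \ref{section}(i), $N$ is the free product of a free group and one group $N_p=N\cap G_p$ for each $N$-orbit in $\Sp$. Now use Lemma \ref{special}. \qed

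\medskip
For a path $\gamma$ let $\gamma_{\leq j}$ be the chain formed by its edges of level at most $j$. The next lemma is the main estimate.

\begin{lemma}\label{cut}
Let $a,b,c$ be as in Lemma \ref{section} and let $a+K\leq j\leq b-K$. Let $\gamma$ be a path in $\Gamma$ whose endpoints lie in the same $[a,b]$-class. Suppose that its edges of level at most $j$ form $k$ subpaths, and that $m$ of its edges have level in $[c-K,j]$. Then there is an integral chain $s$ in $\bigsqcup_Z\Gamma_Z$ with
$$\partial s=\partial\gamma_{\leq j}\quad\hbox{and}\quad|s|\leq C(k+m),$$
where $C$ depends only on $b-a$ and $a-c$.
\end{lemma}

\begin{proof}
Let the $i$th subpath go from $x_i$ to $y_i$. Map the edges of $\Gamma$ to geodesics in $T_{a,b}$. By Lemmas \ref{strip} and \ref{split}, edges of level at most $j$ are sent to paths in $E_{<a}$, and the other edges to paths in $E_{>b}$. The image of $\gamma$ is a cycle, hence zero, so the image of $\gamma_{\leq j}$ is zero too. Therefore there is a permutation $\sigma$ such that $y_i$ and $x_{\sigma(i)}$ lie in the same class $Z_i$ for every $i$.

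Let $\alpha_i$ be the geodesic in $T_c^+$ from $\pi_c(y_i)$ to $\pi_c(x_{\sigma(i)})$. Choose $\sigma$ so that $\sum|\alpha_i|$ is minimal. If $Z_i=Z_l$ then $\alpha_i$ and $\alpha_l$ cross no edge in opposite directions, for otherwise exchanging $\sigma(i)$ and $\sigma(l)$ would decrease the sum. If $Z_i\neq Z_l$ then they share at most $C$ edges by Lemma \ref{section}(ii).

Let $\beta_i$ be the geodesic from $\pi_c(x_i)$ to $\pi_c(y_i)$. The map $\pi_c$ collapses the edges of level less than $c-K$, and there are finitely many $N$-orbits of edges with level in $[c-K,b]$. So $\sum|\beta_i|\leq Cm$. Each cycle of $\sigma$ gives a closed path $\beta_i\alpha_i\beta_{\sigma(i)}\alpha_{\sigma(i)}\cdots$. Lemma \ref{polygon}, with the $\alpha_i$ marked, gives $\sum|\alpha_i|\leq C(k+m)$. Take $s=-\sum\rho_{Z_i}(\alpha_i)$.
\end{proof}

\begin{lemma}\label{undistorted}
For $x,y$ in an $[a,b]$-class $Z$ we have $d_{\Gamma_Z}(x,y)\leq Cd_\Gamma(x,y)$, where $C$ depends only on $b-a$.
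\end{lemma}

\begin{proof}
Let $\gamma$ be a geodesic from $x$ to $y$ and put $j=a+K$. Apply Lemma \ref{cut} to the edges of level at most $j$, and its mirror image to those of level at least $j+1$. The sum of the two resulting chains has boundary $y-x$ and norm at most $C|\gamma|$. Its support contains a path from $x$ to $y$, and this path lies in $\Gamma_Z$.
\end{proof}

\subsection{The isoperimetric inequality}\label{isop}
We define an $H$-graph $\T$. Its vertices of height $j$ are the $[j-2K,j+2K+1]$-classes. Its edges of height $j$ are the $[j-2K,j+2K]$-classes, and such an edge joins the vertices of heights $j-1$ and $j$ that contain it. We write $Z_v$ and $Z_\epsilon$ for the subsets of $X$ given by a vertex $v$ and an edge $\epsilon$. The vertices and edges containing a given $x\in X$ form a line $\ell_x$, and $\T$ is the union of these lines.

Fix $L\geq1$ such that Lemma \ref{section} applies to both windows of height $j$ whenever $c\leq j-L$.

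\begin{lemma}\label{bigtree}
$\T$ is a tree. If $x,y$ are joined by an edge of level $j$, then $\ell_x$ and $\ell_y$ share their edge of height $j$. If $x\neq y$, then $\ell_x$ and $\ell_y$ share at most $L+2K$ edges.
\end{lemma}

\begin{proof}
The second claim follows from Lemma \ref{strip}, and it shows that $\T$ is connected. If $x\neq y$ and their lines share the edge of height $j$, then $j-L<\tp(x-y)\leq j+2K$ by Lemma \ref{section}(i). This gives the third claim.

It remains to show that every edge $\epsilon$, of height $j$ say, disconnects $\T$. Put $[a,b]=[j-2K,j+2K]$ and $Z=Z_\epsilon$. Write $X=Z\sqcup X^+\sqcup X^-$, where $x\notin Z$ is in $X^+$ or $X^-$ according as the geodesic in $T_{a,b}$ from $Z$ to the class of $x$ starts in $E_{>b}$ or in $E_{<a}$. If $v$ has height at least $j$, then points of $Z_v$ are joined in $T_{a,b}$ by edges of $E_{>b}$. So $Z_v$ lies in $Z\cup X^+$ or in $X^-$. If $v$ has height less than $j$, then similarly $Z_v$ lies in $X^+$ or in $Z\cup X^-$. In both cases give $v$ the sign $+$ in the first alternative and $-$ in the second. The sign is constant along $\ell_x$ for $x\notin Z$, and for $x\in Z$ it changes exactly at $\epsilon$. So $\epsilon$ is the only edge whose endpoints have different signs.
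\end{proof}

{\bf Proof of Theorem A b)} Let $\gamma$ be a circuit with vertices $x_1,\ldots,x_n$ and edges $u_i$ joining $x_i$ to $x_{i+1}$, with indices modulo $n$. Let $\Omega$ be the set of $j$ for which $\gamma$ has edges both of level at most $j$ and of level greater than $j$. For $j\in\Omega$ let $k_j$ be the number of maximal subpaths made of edges of level at most $j$, and let $m_j$ be the number of edges with level in $[j-L-K,j]$. Clearly $\sum m_j\leq(L+K+1)n$.

The segments of $\ell_{x_i}$ from height $\lambda(u_{i-1})$ to height $\lambda(u_i)$ form a closed path in $\T$. The $x_i$ are distinct, so Lemmas \ref{bigtree} and \ref{polygon} give
$$2\sum_{j\in\Omega}k_j=\sum_i|\lambda(u_i)-\lambda(u_{i-1})|\leq4(L+2K)n.$$
For $j\in\Omega$, Lemma \ref{cut} gives a chain $s_j$ in $\Gamma[j-2K,j+2K]$ with $\partial s_j=\partial\gamma_{\leq j}$ and $|s_j|\leq C(k_j+m_j)$. For $j\notin\Omega$ we have $\partial\gamma_{\leq j}=0$ and we put $s_j=0$. Then
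$$z_j=(\gamma_{\leq j}-s_j)-(\gamma_{\leq j-1}-s_{j-1})$$
is a cycle in $\Gamma[j-2K-1,j+2K]$. Moreover $\sum z_j=\gamma$ and $\sum|z_j|\leq n+2\sum|s_j|\leq Cn$.

Apply Lemma \ref{section}(iv) to the windows $[j-3K-1,j+3K]$, which are translates of each other. It expresses $\gamma$ as a sum of at most $Cn$ closed paths from a fixed finite set of $H$-orbits. By Theorem \ref{criterion}, $G$ is hyperbolic relative to representatives of the groups $G_p$, $p\in\Sp$. \qed

\section{Proof of Theorem B}

We keep the notation of Section \ref{isop}. Let $J_0\leq G$ be finitely generated, $J=J_0\cap H$ and $M=J\cap N$. Choose a non-empty, connected, $J_0$-invariant subgraph $\Lambda_0$ of $\Gamma$ with finite quotient, and let $Y$ be its vertex set.

\begin{lemma}\label{finite}
For $c<b$ let $E(b,c)$ be the set of edges of $T_c^+$ that lie on a geodesic from $\pi_c(x)$ to $\pi_c(y)$ with $x,y\in Y$ and $\tp(x-y)\leq b$. Then $E(b,c)$ consists of finitely many $M$-orbits. If $\chi(J)=0$ and $b-c$ is fixed, then $E(b,c)$ is empty for all but finitely many $b$.
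\end{lemma}

\begin{proof}
The $\D(J)$-span $U$ of the differences of points of $Y$ is finite-dimensional. Put $U_b=\{w\in U\mid\tp(w)\leq b\}$. We claim that $U_b/U_c$ is finite-dimensional over $\D(M)$. If $\chi(J)=0$ this is clear. In that case $\tp$ takes finitely many values on $U$, which gives the last statement.

Otherwise $J=M\rtimes\langle s\rangle$ with $q=\chi(s)>0$. By (D3), a non-trivial $\D(J)$-linear relation between elements of $U_b$ can be scaled to have coefficients in $\D(M)[s^{-1}]$, not all with zero constant term. The constant terms give a relation in $U_b/U_{b-q}$. So $\dim_{\D(M)}U_b/U_{b-q}\leq\dim_{\D(J)}U$, and the claim follows.

The geodesic from $\pi_c(x)$ to $\pi_c(y)$ is a chain $z\in\Q E_{>c}$ with $\tp(y-x-\partial z)\leq c$. By the claim, among the geodesics in the statement there are $z_1,\ldots,z_k$ such that any other one $z$ satisfies $\tp(\partial z-\sum d_i\partial z_i)\leq c$ for some $d_i\in\D(M)$. All edges involved have level greater than $c$, so $\partial z=\sum d_i\partial z_i$. By (D2) the space $\D(M)\otimes_{\Q M}\Q E$ embeds in $V$, and it is a direct sum indexed by the $M$-orbits in $E$. Hence every edge of $z$ is in the $M$-orbit of an edge of some $z_i$.
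\end{proof}

By Lemma \ref{bigtree}, $\T_Y=\bigcup_{y\in Y}\ell_y$ is a subtree of $\T$. For a vertex $v$ of $\T_Y$ of height $j$ we work in the tree $T_v=T^+_{j-L}$, with metric $d_v$. We omit the map $\pi_{j-L}$ and the subscript $j-L$ from the notation. Put
$$Y_v=\{y\in Y\mid\tp(y-x)\leq j+2K+1\hbox{ for }x\in Z_v\},\qquad\Sigma_v=[Y_v]\cap[Z_v].$$
The tree $\Sigma_v$ contains the non-empty set $Y\cap Z_v$.

By Lemmas \ref{finite} and \ref{section}(ii), the pairs $(v,e)$ with $e$ an edge of $\Sigma_v$ form finitely many $M$-orbits at each height. They form finitely many $J$-orbits in all: if $\chi(J)\neq0$ there are finitely many heights modulo $J$, and if $\chi(J)=0$ only finitely many heights contribute. The same holds for the triples $(v,\epsilon,e)$, where $\epsilon$ is an edge of $\T_Y$ at $v$ and $e$ is an edge of $\Sigma_v\cap[Z_\epsilon]$. Hence there is a constant $B$ such that
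\begin{equation}\label{dense}
\hbox{every vertex of }\Sigma_v\cap[Z_\epsilon]\hbox{ is within distance }B\hbox{ of }Y\cap Z_\epsilon.
\end{equation}

\begin{lemma}\label{project}
Let $\epsilon$ be an edge of $\T_Y$ and $x\in Z_\epsilon$. There is a point $r(x,\epsilon)\in Y\cap Z_\epsilon$, equal to $x$ if $x\in Y$, with the following property. For both endpoints $v$ of $\epsilon$, it lies within distance $2B$ in $T_v$ of the nearest point projection of $x$ to $\Sigma_v$.
\end{lemma}

\begin{proof}
Let $x'$ and $x''$ be the projections of $x$ to $\Sigma_v$ and to its subtree $[Y\cap Z_\epsilon]$. Then $x'$ lies between $x$ and $x''$, so $x'\in[Z_\epsilon]$. By (\ref{dense}) we have $d_v(x',x'')\leq B$. For the lower endpoint $v$, use (\ref{dense}) again to choose $r(x,\epsilon)$ within distance $B$ of $x''$. The tree of the upper endpoint is obtained by collapsing edges. Collapsing does not increase distances and commutes with projection to $[Y\cap Z_\epsilon]$, so the same point works there.
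\end{proof}

Let $\Lambda$ be the union of $\Lambda_0$ and the $J_0$-translates of all the graphs $\rho_{Z_v}(\Sigma_v)$. It is connected and has finitely many $J_0$-orbits of edges, so its vertices are at bounded distance from $Y$. By Section \ref{relhyp}, the following proposition proves Theorem B.

\begin{prop}
There is a constant $C$ with $d_\Lambda(y,y')\leq Cd_\Gamma(y,y')$ for all $y,y'\in Y$.
\end{prop}

\begin{proof}
Let $\beta$ be a geodesic in $\Gamma$ from $y$ to $y'$, of length $n\geq1$. Choose a geodesic $\epsilon_0,\ldots,\epsilon_k$ in $\T$ with $k\geq1$, whose first edge is in $\ell_y$ and whose last edge is in $\ell_{y'}$. It lies in $\T_Y$. By Lemma \ref{bigtree} there is also a path from $\epsilon_0$ to $\epsilon_k$ that runs successively in the lines of the vertices of $\beta$, and it must visit $\epsilon_0,\ldots,\epsilon_k$ in this order. So there are vertices $x_i\in Z_{\epsilon_i}$ occurring in order along $\beta$, repetitions allowed, with $x_0=y$ and $x_k=y'$. Put $y_i=r(x_i,\epsilon_i)$, so $y_0=y$ and $y_k=y'$.

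Let $v$ be the common vertex of $\epsilon_{i-1}$ and $\epsilon_i$. By Lemmas \ref{project} and \ref{undistorted},
$$d_v(y_{i-1},y_i)\leq d_v(x_{i-1},x_i)+4B\leq Cd_\Gamma(x_{i-1},x_i)+4B.$$
The geodesic in $T_v$ from $y_{i-1}$ to $y_i$ lies in $\Sigma_v$. Applying $\rho_{Z_v}$ we get
\begin{equation}\label{step}
d_\Lambda(y_{i-1},y_i)\leq C\,(d_\Gamma(x_{i-1},x_i)+1).
\end{equation}

The sequence $(x_i)$ splits into at most $n+1$ constant runs. By (\ref{step}) it suffices to bound $d_\Lambda(y_i,y_l)$ by a constant when $x_i=\ldots=x_l=x$. In this case $\epsilon_i,\ldots,\epsilon_l$ are consecutive edges of $\ell_x$. Suppose that $i+L+2K\leq m\leq l-L-2K$. Let $j$ be the height of $\epsilon_m$ and $v$ its upper endpoint. The edge of $\ell_x$ of height $j-L-2K$ lies in $\T_Y$, so some $y''\in Y$ has $\tp(y''-x)\leq j-L$. Then $y''\in Y_v$, and $x$ and $y''$ have the same image in $T_v$. Thus this image lies in $\Sigma_v$, and $d_v(x,y_m)\leq2B$. Applying $\rho_{Z_v}$ we get $x\in\Lambda$ and $d_\Lambda(x,y_m)\leq C$.

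So all these $y_m$ are at bounded distance from each other. The run has at most $2(L+2K)$ further steps, and each is bounded by (\ref{step}).
\end{proof}

\section{Proof of Corollary C}

An infinite quasiconvex subgroup of a hyperbolic group has finite index in its normaliser. So a locally quasiconvex hyperbolic group has no subgroup $M\rtimes\Z$ with $M$ infinite and finitely generated.

Conversely, suppose that $G$ has no such subgroup. Then $\Sp=\emptyset$ by Lemma \ref{special}. By Theorems A and B the group $G$ is hyperbolic and locally quasiconvex, and $N$ is free. The group $H$ acts cocompactly on a subtree of $\T$. The vertex and edge stabilisers are the groups $N_Z$, which are finitely generated and free, hence quasiconvex. So $H$ has a quasiconvex hierarchy. Hyperbolic groups with a quasiconvex hierarchy are virtually compact special \cite[Thm.~13.3]{Wi}. \qed

\section{Proofs of Theorems D and E}

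Closed subgroups of a free pro-$p$ group are free pro-$p$ \cite{R-Z}. It follows that each non-trivial element lies in a unique maximal abelian subgroup, which is isomorphic to $\Z_p$ and equal to its normaliser. The next lemma is standard, compare \cite{B-R}.

\begin{lemma}\label{prop}
Let $G$ be a finitely generated dense subgroup of a free pro-$p$ group of rank $d$. Then $G$ is RFRS and $b_1^{(2)}(G)\geq d-1$.
\end{lemma}

\begin{proof}
Let $(\Phi_i)$ be the Frattini series of the pro-$p$ group and $G_i=G\cap\Phi_i$. The abelianisation of $\Phi_i$ is $\Z_p^{d_i}$ with $d_i=(d-1)[G:G_i]+1$. The map $G_i\to\Phi_i/\Phi_{i+1}$ factors through this torsion-free group, so $G$ is RFRS. The image of $G_i$ in $\Z_p^{d_i}$ is dense, so $b_1(G_i)\geq d_i$. Finally $b_1^{(2)}(G)\geq\limsup b_1(G_i)/[G:G_i]$ for any normal chain of finite index subgroups with trivial intersection in a finitely generated group \cite{L-O}.
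\end{proof}

{\bf Proof of Theorem D} a) Let $1\neq G\leq\mathbf F$ be finitely generated. Apply Lemma \ref{prop} to $G$ and to its finitely generated subgroups, each inside its closure. We see that $G$ is RFRS and that its rigid subgroups are abelian. By Theorem A, $G$ is hyperbolic relative to free abelian groups of finite rank, so it is finitely presented.

By Theorem B any two finitely generated subgroups of $\mathbf F$ are relatively quasiconvex in the group they generate. By \cite[Thm.~1.2]{Hr} their intersection is relatively quasiconvex, and hence hyperbolic relative to finitely many parabolic subgroups. These are finitely generated, so the intersection is too.

b) Let $1\neq G\leq\mathbf F$ be finitely generated, let $X=G\sqcup\Sp$ be as above, and let $I_X$ be the kernel of the augmentation $\Z X\to\Z$. By Theorem A c), the $N$-set $N\sqcup\Sp$ is the vertex set of an $N$-tree with trivial edge stabilisers. After attaching free orbits of leaves the same is true of $X$. So $I_X$ is a free $\Z N$-module, and it has projective dimension at most $1$ over $\Z H$.

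Theorem A c) also gives $cd(H)<\infty$, hence $cd(G)<\infty$ by Serre's theorem. So $I_X$ has finite projective dimension over $\Z G$. A finite projective dimension does not change on restriction to a subgroup of finite index, as in \cite[VIII.2]{Br}. Therefore $H_n(G,W\otimes I_X)=0$ for $n\geq2$. It follows that
$$H_n(G,W\otimes\Z\Sp)=H_n(G,W\otimes\Z X)\to H_n(G,W)$$
is an isomorphism for $n\geq3$.

Let $\mathcal A$ be the set of maximal abelian subgroups of $\mathbf F$, with the conjugation action. The stabiliser in $G$ of $A\in\mathcal A$ is $G\cap A$. It is either locally cyclic or a maximal rigid subgroup of $G$, and each maximal rigid subgroup arises from exactly one $A$. Torsion-free locally cyclic groups have no homology above degree $1$. So by Shapiro's lemma $H_n(G,W\otimes\Z\mathcal A)\to H_n(G,W)$ is an isomorphism for $n\geq3$. Taking the direct limit over $G$ and applying Shapiro's lemma again gives the formula. The last statement follows because $H_n(\Z_p,\Z/p)\simeq(\wedge^n\Z_p)\otimes\Z/p=0$ for $n\geq2$. \qed

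\medskip
{\bf Proof of Theorem E} Write $\gamma_n=\gamma_n(F)$ and let $\overline{\gamma_n}$ be its closure in $\widehat F_p$. The maps $F/\gamma_n\to\widehat F_p/\overline{\gamma_n}$ are injective, so $\mathcal F\leq\widehat F_p$. Moreover $\overline{\gamma_n}/\overline{\gamma_{n+1}}\simeq(\gamma_n/\gamma_{n+1})\otimes\Z_p$.

Let $1\neq A\leq\mathcal F$ be abelian and let $n$ be maximal with $A\leq\overline{\gamma_n}$. The closure of $A$ is isomorphic to $\Z_p$. It maps non-trivially, hence injectively, to the torsion-free group $\overline{\gamma_n}/\overline{\gamma_{n+1}}$. The image of $A$ lies in the lattice $\gamma_n/\gamma_{n+1}$ and spans a $\Z_p$-module of rank $1$. So $A$ is cyclic.

Together with Lemma \ref{prop} this shows that $\mathcal F$ has no rigid subgroups, so Corollary C applies to every non-trivial finitely generated $G\leq\mathcal F$. Virtually compact special groups are linear over $\Z$ \cite{H-W}. Since $G$ is torsion-free and virtually free-by-cyclic, $cd(G)\leq2$ by Serre's theorem. Homology commutes with direct limits, so $H_n(\mathcal F,W)=0$ for $n\geq3$.

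Finally let $P$ be a finitely generated parafree group of rank $d\geq1$. For $F$ of rank $d$ it embeds in $\mathcal F$ and is dense in $\widehat F_p$, so only $H_2(P,\Z)$ remains to be computed. The group $P$ has a finite classifying space, and $b_2^{(2)}(P)=0$ because $P$ is virtually free-by-cyclic. Computing the Euler characteristic in two ways and using Lemma \ref{prop} we get
$$1-d+b_2(P)=-b_1^{(2)}(P)\leq1-d.$$
So $b_2(P)=0$. As $cd(P)\leq2$, the group $H_2(P,\Z)$ is torsion-free, hence zero. \qed

\begin{thebibliography}{99}

\bibitem{Ag} I. Agol, Criteria for virtual fibering, J. Topol. 1 (2008).

\bibitem{Al} E. Alibegovi\'c, A combination theorem for relatively hyperbolic groups, Bull. London Math. Soc. 37 (2005).

\bibitem{Ba1} G. Baumslag, Groups with the same lower central sequence as a relatively free group I, Trans. Amer. Math. Soc. 129 (1967).

\bibitem{Ba2} G. Baumslag, Parafree groups, Progr. Math. 248, Birkh\"auser, 2005.

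\bibitem{B-F} M. Bestvina, M. Feighn, A combination theorem for negatively curved groups, J. Differential Geom. 35 (1992).

\bibitem{BNS} R. Bieri, W. D. Neumann, R. Strebel, A geometric invariant of discrete groups, Invent. Math. 90 (1987).

\bibitem{Bo1} A. K. Bousfield, Homological localization towers for groups and $\pi$-modules, Mem. Amer. Math. Soc. 10 (1977), no. 186.

\bibitem{Bo2} A. K. Bousfield, On the $p$-adic completions of nonnilpotent spaces, Trans. Amer. Math. Soc. 331 (1992).

\bibitem{B-R} M. R. Bridson, A. W. Reid, Nilpotent completions of groups, Grothendieck pairs, and four problems of Baumslag, Int. Math. Res. Not. (2015).

\bibitem{Br} K. S. Brown, Cohomology of groups, Springer, 1982.

\bibitem{Da} F. Dahmani, Combination of convergence groups, Geom. Topol. 7 (2003).

\bibitem{F-H} M. Feighn, M. Handel, Mapping tori of free group automorphisms are coherent, Ann. of Math. 149 (1999).

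\bibitem{Fi} S. P. Fisher, On the cohomological dimension of kernels of maps to $\Z$, arXiv:2403.18758.

\bibitem{FLS} S. P. Fisher, M. Linton, P. S\'anchez-Peralta, Coherent RFRS groups, arXiv:2603.16763.

\bibitem{H-W} F. Haglund, D. T. Wise, Special cube complexes, Geom. Funct. Anal. 17 (2008).

\bibitem{Hr} G. C. Hruska, Relative hyperbolicity and relative quasiconvexity for countable groups, Algebr. Geom. Topol. 10 (2010).

\bibitem{Io-M} V. Ionin, R. Mikhailov, The Parafree Conjecture for Lie rings and associative algebras, arXiv:2608.20570.

\bibitem{Iv-M} S. O. Ivanov, R. Mikhailov, On discrete homology of a free pro-$p$-group, Compos. Math. 154 (2018).

\bibitem{Ki} D. Kielak, Residually finite rationally solvable groups and virtual fibring, J. Amer. Math. Soc. 33 (2020).

\bibitem{Ko} D. H. Kochloukova, The free multiplicative Lie algebra $L(P)$ for a finitely generated parafree group $P$, arXiv:2609.19595.

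\bibitem{Li} M. Linton, The geometry of subgroups of mapping tori of free groups, arXiv:2510.03145.

\bibitem{Lu} W. L\"uck, $L^2$-invariants: theory and applications to geometry and $K$-theory, Springer, 2002.

\bibitem{L-O} W. L\"uck, D. Osin, Approximating the first $L^2$-Betti number of residually finite groups, J. Topol. Anal. 3 (2011).

\bibitem{MP} E. Mart\'inez-Pedroza, A note on fine graphs and homological isoperimetric inequalities, Canad. Math. Bull. 59 (2016).

\bibitem{MP-W} E. Mart\'inez-Pedroza, D. T. Wise, Relative quasiconvexity using fine hyperbolic graphs, Algebr. Geom. Topol. 11 (2011).

\bibitem{M-R} M. Mj, L. Reeves, A combination theorem for strong relative hyperbolicity, Geom. Topol. 12 (2008).

\bibitem{Os} D. Osin, On acylindrical hyperbolicity of groups with positive first $\ell^2$-Betti number, Bull. London Math. Soc. 47 (2015).

\bibitem{P-T} J. Peterson, A. Thom, Group cocycles and the ring of affiliated operators, Invent. Math. 185 (2011).

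\bibitem{R-Z} L. Ribes, P. Zalesskii, Profinite groups, 2nd ed., Springer, 2010.

\bibitem{Se} J.-P. Serre, Trees, Springer, 1980.

\bibitem{Wi} D. T. Wise, The structure of groups with a quasiconvex hierarchy, Ann. of Math. Stud. 209, Princeton University Press, 2021.

\end{thebibliography}

\end{document}
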